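\documentclass[11pt,fleqn]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\veps}{\varepsilon}
\newcommand{\E}{{\mathbb E}}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ddim}{ddim}
\DeclareMathOperator{\OPT}{OPT}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{A fully dynamic approximation scheme for\\ Steiner forest in low-dimensional spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show how to maintain a $(1+\veps)$-approximate Steiner forest in any metric space of
constant doubling dimension while pairs are inserted and deleted. Each update takes expected
time polylogarithmic in the aspect ratio of the space. In particular the static problem can be
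approximated in time $n \polylog n$, which improves the bound
$n \cdot 2^{O((\log\log n)^2)}$ of Bartal and Gottlieb \cite{BG-21}.

The proof rests on two structural results. First, every network in a doubling space can be
modified at small cost so that it leaves each cluster of a hierarchy through a constant number
of points. Second, the requirement that the two ends of a pair be connected can be replaced by a
condition that each tree checks on its own.
\end{abstract}

\section{Introduction}

An instance of the Steiner forest problem consists of a finite metric space $S$ and a list of
\emph{pairs} of its points. A solution is a graph on $S$ that connects the two ends of every
pair, and we seek a solution of least total length. Points that occur in a pair are
\emph{terminals}, and the remaining points may be used as junctions. Steiner tree is the case in
which all pairs have a common end. In the \emph{fully dynamic} problem the space is fixed, and
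pairs are inserted and deleted over time.

In general metrics the problem is APX-hard \cite{CC-08}. The factor $2$ of Agrawal, Klein and
Ravi \cite{AKR-95} was only recently improved, by Ahmadi et al.\ \cite{AGHJM-25} and by Gupta and
Traub \cite{GT-25}. Much more is possible in low dimension. Arora \cite{A-98} gave a near-linear
time approximation scheme for Euclidean Steiner tree, and Borradaile, Klein and Mathieu
\cite{BKM-15} gave one for Steiner forest in the plane. Chan, Hu and Jiang \cite{CHJ-16} obtained
a polynomial time scheme for Steiner forest in doubling spaces, building on work on the traveling
salesman problem \cite{T-04,BGK-16}. Bartal and Gottlieb \cite{BG-21} then reduced the running
time to $n\cdot 2^{O((\log\log n)^2)}$, for fixed accuracy and dimension.

For dynamic Steiner tree, {\L}\k{a}cki et al.\ \cite{LOPSZ-15} maintain a
$(6+\veps)$-approximation in general graphs in about $\sqrt n$ time per update, and Chan et al.\
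\cite{CGJWX-23} maintain an implicit $(1+\veps)$-approximation in Euclidean space in
polylogarithmic amortized time. We know of no earlier dynamic approximation scheme for Steiner
forest in doubling spaces. The static schemes are hard to dynamize because they first reshape the
instance. That of \cite{BG-21} partitions the pairs by the method of \cite{BHM-11,EKM-12}, builds
a light spanner on selected points, and cuts out the dense balls. Each of these steps depends on
the current terminals.

\paragraph{Our contribution.}
We prove that these steps are unnecessary, and obtain the following.

\begin{theorem}\label{thm:main}
Fix $\veps>0$ and a bound on the doubling dimension. Let $S$ have $n$ points and aspect ratio
$\Delta$. After preprocessing time $n\polylog\Delta$, a randomized algorithm processes each
insertion or deletion of a pair in expected time $\polylog\Delta$, and maintains a number
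$U\ge\OPT$. For any update sequence fixed in advance, at any given time $U\le(1+\veps)\OPT$ with
probability at least $1-1/n$. When there are $m$ pairs, a solution of weight at most $U$ can be
listed in time $m\polylog\Delta$.
\end{theorem}

The exponents of the polylogarithmic terms depend on $\veps$ and the dimension. For the static
problem one may assume that $\Delta=n^{O(1)}$ and $m<n$, as is done in \cite{BG-21}. Inserting the
pairs one by one then gives:

\begin{theorem}\label{thm:static}
Steiner forest in doubling spaces has a randomized approximation scheme with expected running
time $n\polylog n$.
\end{theorem}

The proof has three parts.
\begin{itemize}
\item
It suffices for the tree containing a terminal to pass near the partner of that terminal, where
nearness is measured against the diameter of the tree. This holds in every metric. In a doubling
space the condition can be checked from a summary of $O(\log\log\Delta)$ bits per tree
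(Section~\ref{sec:tags}). The idea of joining nearby large trees, and charging the smaller one,
comes from \cite{BKM-15,CHJ-16}. Those papers and \cite{BG-21} record how many small cells are
attached to the portals, and our summaries replace these records.
\item
Every graph in a doubling space can be patched, at a factor $1+\veps$ in weight, so that every
cluster has $O(1)$ portals (Section~\ref{sec:portals}). This is an analogue of Arora's structure
theorem, and it assumes neither sparsity nor optimality of the graph. Patching along a net of the
crossing points is due to Talwar \cite{T-04}, and letting the dynamic program try several radii is
due to Bartal, Gottlieb and Krauthgamer \cite{BGK-16}. We charge the patches to the decrease of
Hausdorff content from one scale to another, and these decreases telescope.
\item
It is enough to offer $O(\log\log\Delta)$ random radii at each center. A cluster then has few
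possible shapes, and all of them are fixed before any pair arrives. An update recomputes only the
tables of clusters that contain one of its two ends (Section~\ref{sec:dynamic}).
\end{itemize}

Unlike the algorithm of \cite{BG-21}, ours is randomized. We do not obtain worst-case update
bounds, nor guarantees against an adaptive adversary. As in \cite{CGJWX-23}, the forest is stored
implicitly.

\section{Preliminaries and notation}

\paragraph{Graphs.}
A graph on $S$ is a set of edges between points of $S$. An edge $uv$ weighs $d(u,v)$, and $w(G)$
is the total weight of $G$. We write $B(c,R)$ for the closed ball in $S$ with center $c$ and
radius $R$. A pair $\{v,\bar v\}$ has two \emph{ends}. One is located at $v$ and has
\emph{partner} $\bar v$, and the other is located at $\bar v$ and has partner $v$.

\paragraph{Doubling dimension and hierarchies.}
The space has doubling dimension at most $\ddim$ if every ball is covered by $2^{\ddim}$ balls of
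half its radius. A set is \emph{$s$-separated} if its points are at mutual distance at least $s$.
For $s\le R$, an $s$-separated set has at most $(2R/s)^{O(\ddim)}$ points in a ball of radius $R$.

We scale so that the minimum distance is $1$ and the diameter is at most $\Delta$, where
$\Delta\ge2$. Logarithms are binary, and $P=\lceil\log\Delta\rceil+1$. We use a hierarchy of nets
$N_0\supseteq N_1\supseteq\dots\supseteq N_P$, with $N_i=S$ for $i\le0$. The set $N_i$ is
$2^i$-separated, and every point of $N_{i-1}$ has a fixed parent in $N_i$ within distance $2^i$.
The ancestor $\pi_i(v)\in N_i$ of a point $v$ satisfies $d(v,\pi_i(v))<2^{i+1}$, and $N_P$ is a
single point. The hierarchy can be built in time $n\polylog\Delta$. It then lists
$N_i\cap B(v,2^{i+k})$ in time $2^{O(k)}\polylog\Delta$ \cite{KL-04,HM-06}.

\paragraph{Constants.}
From now on $O(\cdot)$ hides constants that depend only on $\ddim$, and $O_\veps(\cdot)$ hides
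constants that may also depend on $\veps$. We assume that $\veps\le1/40$ is small enough in terms
of $\ddim$, and we prove the ratio $1+O(\veps)$. Note that $\log n=O(\log\Delta)$.

\section{Summarizing a tree}\label{sec:tags}

In this section we relax the connectivity requirement, and then show that the relaxed requirement
can be checked from a short summary.

\subsection{Nearly connected pairs}

A \emph{piece} is a connected graph on some points of $S$, possibly a single point. Different
pieces may overlap.

\begin{lemma}\label{lem:local}
Let $T_1,\dots,T_q$ be pieces, and let $\eta>0$. Suppose that every end is assigned to a piece
$T_a$ that contains its location, and that its partner is within distance $\eta\diam(T_a)$ of
$T_a$. Then there is a solution of weight at most $(1+\eta)\sum_a w(T_a)$.
\end{lemma}

\begin{proof}
Form an auxiliary graph on the pieces, in which each pair joins the two pieces to which its ends
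are assigned. Take a spanning forest of this graph, and root each of its trees. Suppose that $T_a$
has parent $T_b$ through the pair $\{v,\bar v\}$, where the end at $v$ is assigned to $T_a$. Then
$\bar v\in T_b$, so one edge of length at most $\eta\diam(T_a)\le\eta\,w(T_a)$ connects $T_a$ to
$T_b$. Add all these edges. Every piece is charged at most once, and every pair is now connected.
\end{proof}

\subsection{Tags}

Let $T$ be a piece to which some ends are assigned. Let $A$ be its vertex set, and let
$A^+\supseteq A$ consist of $A$ and the partners of these ends.

\begin{definition}
The \emph{tag} of $T$ is $(j,\pi_j(A),\pi_j(A^+))$, where $j\ge0$ is the least integer with
$\diam\pi_j(A^+)\le2^j/\veps$. The tag is \emph{closed} if $\pi_j(A)=\pi_j(A^+)$.
\end{definition}

\begin{lemma}\label{lem:tags}
Tags have the following properties.
\begin{enumerate}
\item
Number: For each point $p$, the pieces containing $p$ have $O_\veps(\log\Delta)$ possible tags.
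\item
Merging: When two pieces are joined by an edge, the new tag is determined by their two tags.
\item
Completeness: If $T$ contains the partners of all its ends, then its tag is closed.
\item
Soundness: If the tag of $T$ is closed, then every such partner is within distance
$16\veps\diam(T)$ of $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), we have $j\le P$. Both sets lie in $N_j\cap B(\pi_j(p),2^j/\veps)$, which has
$O_\veps(1)$ points.

For (ii), a level that satisfies the diameter condition for a union satisfies it for both parts.
So the new level is at least the larger of the two old levels. At every such level the images of
$A$ and $A^+$ are obtained from the old tags by taking ancestors and unions.

In (iii) we have $A=A^+$.

For (iv), if $j=0$ then $A=A^+$. Otherwise the minimality of $j$ gives
$\diam A^+>2^{j-1}/\veps-2^{j+1}$. Every point of $A^+$ shares its level-$j$ ancestor with a point
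of $A$, and so is within distance $2^{j+2}$ of $A$. Hence
\[
\diam A>2^{j-1}/\veps-2^{j+1}-2^{j+3}\ge 2^j/(4\veps),
\]
and $2^{j+2}\le16\veps\diam A$.
\end{proof}

\section{Inducing few portals}\label{sec:portals}

We now define a family of clusterings that does not depend on the pairs, and prove that any graph
can be made to fit one of them.

\subsection{Clustering}

Set $K=\lceil\log(P/\veps)\rceil+1$. For every level $-2\le i\le P$ and every $z\in N_i$, draw $K$
radii uniformly from $[2\cdot2^i,3\cdot2^i]$, all independently. The resulting balls around $z$
are the \emph{sampled balls} of $(i,z)$.

A \emph{clustering} is built from the top down. Every cluster has a level $i$ and a center
$c\in N_i$, and is contained in a sampled ball of $(i,c)$. The set $S$ is the only cluster of level
$P$. Consider a cluster of level $i>-2$ with center $c$. Let $z_1,z_2,\dots$ be the $O(1)$ points
of $N_{i-1}\cap B(c,4\cdot2^i)$, in a fixed order. Start with $X$ equal to the cluster. For each
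$z_h$ in turn, choose one sampled ball $B$ of $(i-1,z_h)$, make $X\cap B$ a cluster of level $i-1$
with center $z_h$, and continue with $X\setminus B$. This step is a \emph{split of level $i-1$},
and $X\cap B$ and $X\setminus B$ are its \emph{sides}.

Nothing remains after the last split, since the ancestor $\pi_{i-1}(v)$ of any point $v$ of the
cluster is one of the $z_h$, and its sampled balls contain $v$. Clusters of level $-2$ have at
most one point. We call $S$ and the sides of all splits the \emph{regions} of the clustering. Given
a graph, a \emph{portal} of a region is a point of the region that has an edge leaving it.

\begin{theorem}\label{thm:structure}
There is a constant $r=O_\veps(1)$ for which the following holds. For every graph $F$ on $S$,
fixed independently of the radii, there are a clustering and a graph $F'$ satisfying:
\begin{enumerate}
\item
Connectivity: Points connected in $F$ are connected in $F'$.
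\item
Portals: Every region has at most $r$ portals in $F'$.
\item
Weight: $\E\,w(F')\le(1+O(\veps))\,w(F)$.
\item
Levels: Let $\Gamma$ be the sum of $2^{i(e)}$ over the edges $e$ of $F'$, where $i(e)$ is the level
of the split that separates the endpoints of $e$. Then $\E\,\Gamma=O(P)\,w(F)$.
\end{enumerate}
\end{theorem}

The rest of this section proves the theorem.

\subsection{Patching one split}

We use a discrete form of one-dimensional Hausdorff content (see \cite{M-95}).

\begin{definition}
For a graph $G$ and $s>0$, consider the finite families of balls of radius at most $s$. The cost
of a family is the sum of its radii, plus the weight of the edges of $G$ whose two endpoints do not
lie in a common ball of the family. The \emph{content} $H_s(G)$ is the least such cost.
\end{definition}

The content is monotone and subadditive in $G$, and is non-increasing in $s$. It is at most $w(G)$,
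with equality when $s<1$. If $G$ lies in a ball of radius $s$, then $H_s(G)\le s$.

We start from $F$ and perform the splits from the top down. Each split changes only edges inside
the region being split. The construction uses $\gamma=\veps/200$ and three constants
$k_0,r_0,r=O_\veps(1)$. The value of $k_0$ is set in Lemma~\ref{lem:weight} and depends only on
$\veps$ and $\ddim$. Then $r_0$ is set in Lemma~\ref{lem:good}, and $r$ in
Lemma~\ref{lem:count}.

Consider a split of level $i$ with center $z$, applied to a region $X$. Put $\rho=2^i$, so that $X$
lies in a ball of radius $6\rho$. Let $G$ be the set of current edges inside $X$, and let $\Pi$ be
the set of portals of $X$. We assume inductively that $|\Pi|\le r$. Define
\[
a_k=H_{2^{-k}\rho}(G)/\rho ,\qquad
\kappa=\min\{k\ge k_0: a_{k+1}>12\},
\]
with $\kappa=\infty$ if there is no such $k$. The sequence $a_k$ is non-decreasing. Since
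$H_{6\rho}(G)\le6\rho$,
\begin{equation}\label{eq:drop}
a_k\rho\le2\bigl(H_{2^{-k}\rho}(G)-H_{6\rho}(G)\bigr)\qquad\text{for all }k>\kappa .
\end{equation}

Given a radius $R$, an edge of $G$ is \emph{cut} if exactly one of its endpoints lies in $B(z,R)$.
The \emph{margin} of a point $p$ is $|d(z,p)-R|$. On each side separately, consider the endpoints
of the cut edges, and choose among them nested sets $M_{k_0}\subseteq M_{k_0+1}\subseteq\cdots$,
where $M_k$ is a maximal $2^{-k}\rho$-separated subset. For large $k$, and for $k=\infty$, the set
$M_k$ contains all these endpoints. Let $n_k$ be the total size of $M_k$ on the two sides.

Call $R$ \emph{good} if the following hold, where the expectation is over a uniform radius in
$[2\rho,3\rho]$:
\begin{itemize}
\item[(a)] $n_\kappa\le r_0$;
\item[(b)] at most $r/2$ points of $\Pi$ have margin at most $\rho/50$;
\item[(c)] $\sum_{k>\kappa}2^{-k}n_k$ is at most $8$ times its expectation;
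\item[(d)] at most $8w(G)/\rho$ edges are cut.
\end{itemize}

\begin{lemma}\label{lem:good}
For a uniform radius, $\E\,n_k=O(a_k)$ for every finite $k\ge k_0$. For a suitable $r_0\ge2$
depending only on $k_0$ and $\ddim$, the radius is good with probability at least $1/2$.
\end{lemma}

\begin{proof}
Put $s=2^{-k}\rho$, and take a family of balls attaining $H_s(G)$. A ball of radius $t$ in the
family contains a cut edge only if its center has margin at most $t$. This has probability at most
$2t/\rho$, and the ball contains $O(1)$ points of each set $M_k$. An edge $e$ that lies in no ball
is cut with probability at most $w(e)/\rho$, and has two endpoints. Summing gives
$\E\,n_k=O(a_k)$.

If $\kappa=k_0$, then $n_\kappa\le2^{O(k_0)}$ by the packing bound. If $k_0<\kappa<\infty$, then
$a_\kappa\le12$, so $\E\,n_\kappa=O(1)$. If $\kappa=\infty$, then $w(G)\le12\rho$, so
$\E\,n_\kappa\le24$. We can therefore choose $r_0$ so that (a) fails with probability at most
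$1/8$. The expected number of points counted in (b) is at most $r/25$, so (b) fails with
probability at most $2/25$. By Markov's inequality, each of (c) and (d) fails with probability at
most $1/8$.
\end{proof}

\paragraph{Good splits.}
If one of the first $K-1$ radii sampled for $(i,z)$ is good, we use it, and modify the graph in
three steps.
\begin{itemize}
\item[1.]
On each side and for each $k>\kappa$, join every point of $M_k\setminus M_{k-1}$ to a nearest point
of $M_{k-1}$. Every endpoint of a cut edge is now connected, within its side, to a
\emph{representative} in $M_\kappa$ at distance at most $2^{1-\kappa}\rho$.
\item[2.]
Replace each cut edge by the edge between the representatives of its endpoints, and keep only a
spanning forest of these new edges. We call the kept edges \emph{crossing edges}.
\item[3.]
Suppose that an endpoint $p\notin\Pi$ of a crossing edge has margin greater than $\rho/100$, and
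that some $o\in\Pi$ satisfies $d(p,o)\le\gamma\rho$. Then $o$ is on the same side as $p$. Add the
edge $po$, and move all crossing edges from $p$ to $o$. Do this for every such $p$.
\end{itemize}
The \emph{charge} of a step is the weight of the edges that it adds inside the sides, plus the
amounts by which it lengthens the crossing edges. There are at most $n_\kappa$ crossing edges, and
$n_\kappa\le n_{\kappa+1}$. So the charge of steps 1 and 2 is
$O(\rho\sum_{k>\kappa}2^{-k}n_k)$, which is zero when $\kappa=\infty$. By (c),
Lemma~\ref{lem:good} and \eqref{eq:drop}, it is at most
\begin{equation}\label{eq:charge}
O(1)\sum_{k>k_0}2^{-k}\bigl(H_{2^{-k}\rho}(G)-H_{6\rho}(G)\bigr).
\end{equation}
Step 3 has charge at most $4\gamma\rho$ for each crossing edge that it moves. Such an edge ends up
with an endpoint of margin at least $\rho/200$, so the charge is at most $4\veps$ times its final
length.

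\paragraph{Exceptional splits.}
If none of the first $K-1$ radii is good, we use the last one. If it cuts no edge, we change
nothing. Otherwise we choose a \emph{hub} on each side. The hub is a point of $\Pi$ if the side
contains one, and is arbitrary otherwise. We delete the cut edges, join their endpoints to the hubs
of their sides, and add one crossing edge between the two hubs. The charge is defined to be
$36\rho$ times the number of cut edges, and it covers all the added edges.

The sets $X,G,\Pi$ depend only on the radii of the splits leading to $X$, and $(i,z)$ does not
occur among those splits. Conditioned on them, the expected charge from the exceptional case is
therefore at most
\begin{equation}\label{eq:exceptional}
2^{-(K-1)}\cdot36\,w(G).
\end{equation}

Both kinds of split preserve connectivity, and a crossing edge is never changed by a later split.
We let $F'$ be the final graph. It consists of the crossing edges of all splits, and satisfies (i).

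\subsection{Counting portals}

A region inherits portals from all the splits above it. Condition (b) and step 3 prevent them from
accumulating in one place.

\begin{lemma}\label{lem:count}
For a suitable $r=O_\veps(1)$, every region has at most $r$ portals.
\end{lemma}

\begin{proof}
The set $S$ has no portals. Let $Y$ be a side of a split of level $i$, and assume the bound for the
regions above it. Every edge leaving $Y$ is a crossing edge of a split leading to $Y$. Say that a
portal of $Y$ is \emph{born} at the first of these splits at which it is an endpoint of a crossing
edge. At most $r_0$ portals are born at any split.

Put $D=\lceil\log(12/\gamma)\rceil$. Only $O(D)$ splits leading to $Y$ have level below $i+D$. They
account for at most $r_1=O(Dr_0)$ portals.

Among the remaining splits, take the last one at which a portal $p$ of $Y$ is born, if there is one.
Let $\rho$ and $\Pi$ refer to this split. Then $\diam Y\le12\cdot2^i\le\gamma\rho$. Suppose that
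some portal $o$ of $Y$ was born earlier. Then $o\in\Pi$, it is on the same side as $p$, and
$d(p,o)\le\gamma\rho$. The split is not exceptional, since the hub of this side would then lie in
$\Pi$. Since step 3 did not replace $p$, its margin is at most $\rho/100$. Hence every such $o$ has
margin at most $\rho/50$, and by (b) there are at most $r/2$ of them.

In total $Y$ has at most $r_1+r_0+r/2$ portals. We take $r=2(r_1+r_0)$.
\end{proof}

\subsection{Bounding the weight}

Let $W$ be $w(F)$ plus the sum of all charges. The current graph never weighs more than $W$. Every
cut edge is an edge of $F$ or an edge added inside a side, and is cut only once. So if $D_i$
denotes the weight of the edges cut at level $i$, then $\sum_iD_i\le W$.

\begin{lemma}\label{lem:weight}
For a suitable $k_0=O(\log(1/\veps))$, we have $\E\,W\le(1+O(\veps))\,w(F)$.
\end{lemma}

\begin{proof}
We first sum \eqref{eq:charge} over all splits. Fix $k$, and fix one of the $O(1)$ positions $h$ in
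the order of the splits of a cluster. For $-2\le i<P$, consider the moment when all splits of
levels above $i$ have been performed, as have the splits of level $i$ in positions before $h$. At
this moment the unsplit regions partition $S$. Let $\mathcal G_i$ be the collection of graphs
inside these regions, and put
\[
\Phi_i=\sum_{G\in\mathcal G_i}H_{6\cdot2^i}(G).
\]
For $i<-2$ put $\Phi_i=D_i=0$.

Let $i'=i-k-3$. An edge of a graph in $\mathcal G_i$ either lies in a graph of $\mathcal G_{i'}$ or
is cut at a level between $i'$ and $i$. If $i'<-2$, the second case always holds. Each region at
the later moment lies in one region at the earlier moment, and $6\cdot2^{i'}\le2^{i-k}$. The
properties of the content therefore give
\[
\sum_{G\in\mathcal G_i}H_{2^{i-k}}(G)\le\Phi_{i'}+D_{i'}+\dots+D_i .
\]
Subtract $\Phi_i$ and sum over $-2\le i<P$. Since $\sum_i\Phi_{i-k-3}\le\sum_i\Phi_i$, we obtain
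\[
\sum_i\sum_{G\in\mathcal G_i}\bigl(H_{2^{i-k}}(G)-H_{6\cdot2^i}(G)\bigr)\le(k+4)\,W .
\]
All terms on the left are non-negative, and they include the terms of all splits in position $h$.
So the sum of \eqref{eq:charge} over all splits is $O(W)\sum_{k>k_0}(k+4)2^{-k}$. We choose $k_0$ to
make this at most $\veps W$.

The charges of step 3 total at most $4\veps\,w(F')\le4\veps W$.

The graphs $G$ of the splits with a given level and position are disjoint, so the sum of $w(G)$
over all splits is $O(P)W$. By \eqref{eq:exceptional}, the exceptional splits have expected total
charge $O(P2^{-K})\,\E\,W=O(\veps)\,\E\,W$.

Altogether $\E\,W\le w(F)+O(\veps)\,\E\,W$. The construction has finitely many possible outcomes, so
$\E\,W$ is finite and the lemma follows.
\end{proof}

This proves item (iii) of Theorem~\ref{thm:structure}. For (iv), a good split contributes at most
$8w(G)$ to $\Gamma$ by (d), and an exceptional split contributes at most its charge. Hence
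$\Gamma=O(P)W$, and the theorem is proved.

\section{Dynamic programming}\label{sec:dynamic}

The dynamic program optimizes over all clusterings at once. We first bound the number of regions
that it must consider, and then describe its tables and their maintenance.

\subsection{Describing regions}

A \emph{constraint} is a sampled ball $B(z,R)$ or its complement. A constraint of level at least
$i-1$ is \emph{relevant} to $(i,c)$ if $|d(c,z)-R|\le3\cdot2^i$. If it is not relevant, it contains
either all of $B(c,3\cdot2^i)$ or none of it.

A \emph{node} is a tuple $(i,c,h,\Sigma)$. It stands for a cluster of level $i$ with center $c$,
after its first $h$ splits. Here $\Sigma$ is a set of constraints relevant to $(i,c)$, at most one
for each level and center. It includes a sampled ball of $(i,c)$ itself, and its constraints of
level $i-1$ have centers among $z_1,\dots,z_h$. The \emph{region} of the node is the intersection of
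the constraints in $\Sigma$.

Each choice of a ball $B$ for the next split gives the node two \emph{children}. The inner child
has level $i-1$ and center $z_{h+1}$, and the outer child has the form $(i,c,h+1,\cdot)$. Their
constraints are obtained by adding $B$ or its complement to $\Sigma$, and discarding the
constraints that are irrelevant to the child. A discarded constraint either is redundant or shows
that the child's region is empty, and in the second case we mark the child as empty. The regions of
the two children partition the region of the node. Every clustering is obtained by following such
choices from a root node of level $P$.

\begin{lemma}\label{lem:nodes}
For each $(i,c)$, the expected number of nodes $(i,c,\cdot,\cdot)$ is
$K^{O(\log K)}=O_\veps(\log\Delta)$.
\end{lemma}

\begin{proof}
At each level $j\ge i-1$, only $O(1)$ centers $z$ are close enough to $c$ to have a relevant ball.
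Let $b_{j,z}$ be the number of relevant sampled balls of $(j,z)$. These variables are independent,
and $\E\,b_{j,z}\le6K2^{i-j}$. There are at most $\prod_{j,z}(1+2b_{j,z})$ choices for $\Sigma$, and
the expectation of this product is at most
\[
\prod_{j\ge i-1}\bigl(1+12K2^{i-j}\bigr)^{O(1)}=K^{O(\log K)} .
\]
There are $O(1)$ choices for $h$.
\end{proof}

These nodes can be listed in polylogarithmic time each, by inspecting the nearby centers at every
level.

\subsection{Dynamic program}

\paragraph{Configurations.}
The \emph{legal points} of a node $(i,c,h,\Sigma)$ are those of $N_{i-K}\cap B(c,4\cdot2^i)$. A
\emph{partial solution} for the node is a collection of pieces, together with an assignment of every
end located in its region to a piece containing that location. Each piece is \emph{finished} or
\emph{open}. A finished piece must have a closed tag. An open piece has a non-empty \emph{list} of
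legal points that it contains, and the lists have total length at most $r$.

The \emph{configuration} of a partial solution records the list and the tag of each open piece.
There are $2^{O(K)}$ legal points, so by Lemma~\ref{lem:tags}(i) a node has $\polylog\Delta$
configurations. For each of them, the table of the node holds the least weight of a partial solution
produced by the following rules.

\paragraph{Table computation.}
A node is \emph{live} if its region contains a terminal, and \emph{idle} otherwise.
\begin{itemize}
\item
At an idle node we try all collections of trees on legal points, with at most $2r$ vertices in
total, and all choices of lists. This table depends only on the level and the center, and is
computed whenever it is needed.
\item
At a live node of level $-2$ the region is $\{c\}$. The only partial solutions consist of the piece
$\{c\}$, with all ends located at $c$ assigned to it. The piece may be open with list $\{c\}$, or
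finished if its tag is closed.
\item
At any other live node we try each of the $K$ balls for the next split, and each pair of
configurations of the two children. We add up to $r$ new one-point pieces, each listing a legal
point. We then repeatedly join two open pieces by an edge between listed points, where an edge of
length zero is allowed. Finally, each resulting piece is either declared finished, provided that its
tag is closed, or keeps a non-empty set of those of its listed points that are legal. We try all ways
of doing this that leave lists of total length at most $r$.
\end{itemize}
A live node with no split left has no finite entries. Such a node does not occur in any clustering.
The tags are computed by Lemma~\ref{lem:tags}(ii). Given the tables of its live children, the table
of a node is computed in time $\polylog\Delta$.

Let $V$ be the entry of the root for the empty configuration.

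\begin{lemma}\label{lem:correct}
We always have $\OPT\le(1+16\veps)V$. For a set of pairs fixed independently of the radii,
$\E\,V\le(1+O(\veps))\OPT$.
\end{lemma}

\begin{proof}
By induction, every finite entry is the weight of a partial solution with the stated configuration.
For the entry $V$, all ends are assigned and all pieces are finished. The first claim follows from
Lemma~\ref{lem:tags}(iv) and Lemma~\ref{lem:local}.

For the second claim, apply Theorem~\ref{thm:structure} to an optimal forest. Follow the resulting
clustering from the root, and stop at idle nodes. For each node reached, say with level $i$ and
region $X$, we build a partial solution with the following properties. It has one open piece for
each component of $F'[X]$ that contains a portal of $X$. That piece contains the terminals of the
component, and is assigned their ends. Its list consists of the points $\pi_{i-K}(v)$ for the
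portals $v$ of the component. These points are legal, and there are at most $r$ of them in all.

At an idle node, consider a component with $q\ge1$ portals. Take a minimal subtree that spans them,
and shortcut its other vertices of degree two. This leaves fewer than $2q$ vertices. Mapping them by
$\pi_{i-K}$ adds weight $O(q2^{i-K})$. At a live node of level $-2$ we use the piece $\{c\}$. If $c$
is not a portal, then it is isolated in $F'$, so it is the partner of each of its ends and the piece
can be finished.

At any other node, start from the partial solutions of the two children. For each edge of $F'$
between the two sides, join the listed points that stand for its endpoints, unless they already
belong to the same piece. This adds $O(2^{i-K})$ to the length of the edge. For each portal $v$ of
$X$ on the inner side, join $\pi_{i-1-K}(v)$ to a new one-point piece at $\pi_{i-K}(v)$, at cost at
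most $2^{i-K}$. If a resulting piece corresponds to a component with no portal of $X$, then that
component is a whole component of $F'$. The piece therefore contains the partners of all its ends,
and by Lemma~\ref{lem:tags}(iii) it may be finished. All these steps are among those that the program
tries.

It remains to add up the excess over $w(F')$. The lengthened edges contribute $O(2^{-K})\Gamma$. A
point $v$ pays $O(2^{i-K})$ for each level $i$ at which it is a portal. These payments form a
geometric series. Its sum is $O(2^{i(e)-K})$, where $e$ is an edge at $v$ with the largest $i(e)$.
So the payments also total $O(2^{-K})\Gamma$. Theorem~\ref{thm:structure} now gives
\[
\E\,V\le\bigl(1+O(\veps)+O(P2^{-K})\bigr)\OPT=(1+O(\veps))\OPT .\qedhere
\]
\end{proof}

\subsection{Updates and output}

We can now prove Theorem~\ref{thm:main}. The preprocessing builds the hierarchy and draws the radii.

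\paragraph{Updates.}
We keep the live nodes in a dictionary. With each we store its table, the choices that attain the
entries, and the number of ends located in its region. For every terminal $c$ and level $j$ we also
keep the multiset of level-$j$ ancestors of its partners. From these multisets the tag of the piece
$\{c\}$ is found in polylogarithmic time, because a level with more than $O_\veps(1)$ distinct
ancestors fails the diameter condition.

The table of a node depends only on the ends located in its region. When a pair $\{v,\bar v\}$ is
inserted or deleted, only the nodes whose regions contain $v$ or $\bar v$ are affected. At level $i$
their centers lie within distance $3\cdot2^i$ of one of these two points, so there are $O(1)$ such
centers. We list all nodes with these centers, test which regions contain $v$ or $\bar v$, and update
their counters. We then recompute their tables in order of increasing level, and within a level in
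order of decreasing $h$. By Lemma~\ref{lem:nodes}, this takes expected time $\polylog\Delta$.

\paragraph{The estimate.}
By Lemma~\ref{lem:correct}, the quantity $(1+16\veps)V-\OPT$ is non-negative and has expectation
$O(\veps)\OPT$. With probability at least $1/2$ it is at most twice this expectation. We run
$\lceil\log n\rceil$ independent copies of the structure, and let $U$ be the least value of
$(1+16\veps)V$. After rescaling $\veps$, this gives the stated guarantee.

\paragraph{Output.}
In the copy that attains $U$, follow the stored choices from the root, and stop at idle nodes. Each
terminal lies in $O(P)$ regions of the resulting clustering. So we visit $O(mP)$ nodes, and each
contributes $O(r)$ edges. This recovers the pieces and the assignment of the ends.

We then add the edges of Lemma~\ref{lem:local}. Suppose that a piece whose tag has level $j$ must be
joined to a partner $\bar v$. We look up a vertex of the piece with the same level-$j$ ancestor as
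$\bar v$, which exists because the tag is closed. By the proof of Lemma~\ref{lem:tags}(iv), this edge
has length at most $16\veps$ times the diameter of the piece. The result is a solution of weight at
most $U$, found in time $m\polylog\Delta$. \qed

\end{document}
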